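# Finite element averaging and pointwise best approximation on shape-regular meshes

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper proves that the Ritz projection is stable in non-energy norms on every shape-regular simplicial mesh, provided the polynomial degree exceeds a threshold depending only on the domain and on the shape-regularity constant. No quasi-uniformity, grading, or angle condition is needed, and the space dimension is arbitrary. On Lipschitz polyhedra, we obtain the weak discrete maximum principle and best approximation in $L^\infty$ up to one logarithm. On convex polyhedra, we also obtain stability in $W^{1,p}$ for $1\le p<\infty$, stability in $W^{1,\infty}$ up to one logarithm, and an $L^2$ error estimate with the local mesh-size. Neither logarithm can be removed. The main tool is a weighted averaging of Bernstein coefficients.

## 1. Introduction

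Consider the Dirichlet problem for the Laplace operator in a Lipschitz polyhedron $D\subset\mathbb R^d$, $d\ge2$, of unit diameter. Let $P$ be the space of continuous piecewise polynomials of degree $k$ on a simplicial mesh, let $P_0:=P\cap H^1_0(D)$, and let $R$ be the Ritz projection onto $P_0$. On any mesh, $Ru$ is the best approximation of $u$ in the energy norm. The corresponding theory in $L^\infty$ and $W^{1,p}$ mostly requires a mesh-size that is nearly constant or varies slowly. Standard adaptive algorithms only guarantee shape-regularity, and it is a long-standing question what remains of this theory on such meshes; see the discussion in [4].

Our goal is to show that a fixed, sufficiently high degree makes grading conditions unnecessary. Let $h$ be the piecewise constant mesh-size function and let $\Lambda_h:=1+\log(1/\min h)$. We prove that there is $k_0$, depending only on $D$ and on the shape-regularity constant, such that, for all $k\ge k_0$,

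$$\|u-Ru\|_{L^\infty(D)}\le c_k\Lambda_h\min_{v_h\in P_0}\|u-v_h\|_{L^\infty(D)},\tag{1.1}$$

$$\|v_h\|_{L^\infty(D)}\le c_k\|v_h\|_{L^\infty(\partial D)}\quad\text{for all discrete harmonic }v_h\in P,\tag{1.2}$$

and, if $D$ is convex,

$$\|\nabla Ru\|_{L^p(D)}\le c_k\min(p,\Lambda_h)\|\nabla u\|_{L^p(D)},\qquad 1\le p\le\infty,\tag{1.3}$$

$$\|u-Ru\|_{L^2(D)}\le c\min_{v_h\in P_0}\|h\nabla(u-v_h)\|_{L^2(D)}.\tag{1.4}$$

On nonconvex polyhedra, $R$ is stable in $W^{1,p}$ whenever the continuous problem is well-posed in that space, with a threshold that also depends on $p$. In particular, one threshold serves all the meshes obtained from a given initial mesh by newest vertex bisection. We do not compute $k_0$, and we claim no stability for $k<k_0$.

These results compare with earlier work as follows. On quasi-uniform meshes, estimates of the type (1.1) and (1.3) are classical; see [25, 23, 16, 6]. The principle (1.2) on such meshes is due to Schatz [24] for polygons and to Leykekhman and Li [18] for convex polyhedra. The latter paper leaves graded meshes and nonconvex polyhedra open. Gao and Qiu [13] treat linear elements on nonobtuse quasi-uniform meshes of nonconvex polyhedra. The closest results on graded meshes are the pointwise estimates of Eriksson [9] and of Demlow, Leykekhman, Schatz, and Wahlbin [4], and the $L^2$ estimates of Demlow and Stevenson [5]. All three assume that the grading is sufficiently mild. Prescribed corner gradings in polygons are analyzed by Li [20]. Under shape-regularity alone, the global stability results known to us concern norms close to the energy norm; see Diening and Storn [7], Gantumur [12], and the references therein. The optimality theory for adaptive methods in [12] assumes uniform discrete stability in $W^{1,p}$ and verifies it for $p$ near $2$. Theorems 6.1 and 6.3 provide this stability, at high degree, in the whole range of well-posedness.

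Our main tool resembles the two-step construction of Ern and Guermond [10], which builds on Oswald's averaging: one approximates locally, ignoring continuity, and then averages the degrees of freedom. We apply a weighted averaging to the product of a finite element function with a cutoff function. The superapproximation argument of Nitsche and Schatz [22] interpolates this product instead, and it produces a small factor when the cutoff is spread over many cells. (Its refinement in [3] gives local energy estimates on shape-regular meshes.) Averaging Bernstein coefficients with barycentric weights produces the factor $1/k$ even if the cutoff drops from one to zero across a single cell. It follows that discrete harmonic functions are nearly harmonic at the scale of one cell. The operator from [10] then reduces global stability to estimates for the continuous problem. For the $L^2$-projection, a beneficial effect of the degree on the admissible grading is known from [2, 8], and degree-preserving splittings over vertex patches appear in [8].

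The notation is fixed in §2, and the averaging operator is analyzed in §3. The Galerkin error is split into local contributions in §4. We prove (1.1)–(1.2) in §5 and (1.3)–(1.4) in §6, where the logarithms are also shown to be necessary. Two technical results on the Laplace operator, which do not depend on §§3–6, are postponed to §7.

## 2. Finite elements

This section collects the notation and the mesh properties that we need. The set $D$ is open and connected, and its boundary is locally a Lipschitz graph. We set $V:=H^1_0(D)$ and $a(v,w):=\int_D\nabla v\cdot\nabla w$. Functions in $V$ are extended by zero. The norm of $L^2(S)$ is denoted by $\|\cdot\|_S$, and $\|\cdot\|:=\|\cdot\|_D$.

### 2.1. Meshes

Let $\mathcal T$ be a matching mesh of closed simplices covering $\overline D$ exactly. Our only assumption is that the diameter $h_K$ of each cell $K$ is at most $\sigma$ times the diameter of its inscribed ball. A constant is *uniform* if it depends only on $D$ and $\sigma$. The symbols $\lesssim$ and $\simeq$ hide uniform constants. We write $\lesssim_k$ and $\simeq_k$ when the constants may also depend on $k$.

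Let $K^0:=K$, and let $K^{n+1}$ be the union of the cells that meet $K^n$. Only boundedly many layers are used. The patch $K^n$ consists of a uniformly bounded number of cells of diameter $\simeq h_K$, connected through faces. Hence the patches $(K^n)_{K\in\mathcal T}$ have bounded overlap.

Let $\omega_n$ be the continuous piecewise affine function equal to one at the vertices in $K^n$ and to zero at the others. It vanishes outside $K^{n+1}$, and $|\nabla\omega_n|\lesssim h_K^{-1}$. The geodesic and Euclidean distances in $D$ are equivalent, so $\operatorname{dist}(K^n,\overline D\setminus K^{n+1})\gtrsim h_K$. Consequently, there is a smooth function $\psi_n$ with $|\nabla^j\psi_n|\lesssim h_K^{-j}$ for $j\le2$, which equals one within a distance $\simeq h_K$ of $K^n$ and zero within such a distance of $\overline D\setminus K^{n+1}$.

The Poincaré inequality on patches (see [10, §5]) gives

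$$\|v-\bar v\|_{L^p(K^n)}\lesssim h_K\|\nabla v\|_{L^p(K^{n+1})},\qquad v\in V,\ p\in\{1,2\},\tag{2.1}$$

with a constant $\bar v$. We take $\bar v=0$ if $K^n$ meets $\partial D$, which is possible because $K^{n+1}$ then contains a boundary face.

For two cells, we set $r_{KL}:=h_K+h_L+\operatorname{dist}(K,L)$. This quantity satisfies the triangle inequality. We say that $L$ is *near* $K$ if $K^7\cap L^7\ne\emptyset$. There are boundedly many such cells, and they satisfy $r_{KL}\simeq h_K\simeq h_L$. Otherwise $L$ is *far* from $K$, and the above separation property yields

$$\operatorname{dist}(K^6,L^6)\simeq r_{KL}.\tag{2.2}$$

### 2.2. Spaces and operators

For $u\in W^{1,1}_0(D)$, the function $Ru\in P_0$ is defined by $a(u-Ru,\phi_h)=0$ for all $\phi_h\in P_0$. A function $v_h\in P$ is *discrete harmonic* if $a(v_h,\phi_h)=0$ for all $\phi_h\in P_0$. We denote by $V(K^n)$ and $P_0(K^n)$ the subspaces of $V$ and $P_0$ whose members vanish outside $K^n$.

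Let $\mathcal I$ be the lowest-order operator of [10, §6]. It takes the cellwise $L^2$-projection onto affine functions, averages the resulting values at each interior vertex, and assigns zero to the boundary vertices. By [10, Thm. 6.4], whose proof also applies in $W^{1,1}$,

$$h_K^{-1}\|v-\mathcal Iv\|_{L^p(K)}+\|\nabla(v-\mathcal Iv)\|_{L^p(K)}\lesssim\|\nabla v\|_{L^p(K^1)},\tag{2.3}$$

for all $v\in W^{1,p}_0(D)$ and $p\in\{1,2\}$.

### 2.3. Local oscillation

Let $\mathcal L_K$ be the space of the affine functions that vanish on $K^5\cap\partial D$. We define the seminorm

$$\operatorname{osc}_K(v):=\min_{\ell\in\mathcal L_K}\big(\|\nabla(v-\ell)\|_{K^5}+h_K^{-1}\|v-\ell\|_{K^5}\big),$$

and the vector $\operatorname{osc}(v):=(\operatorname{osc}_K(v))_{K\in\mathcal T}$.

**Lemma 2.1 (Bounds on the oscillation).** *We have*

$$\operatorname{osc}_K(v)\lesssim\|\nabla v\|_{K^6},\qquad\operatorname{osc}_K(v)\lesssim h_K\|\nabla^2v\|_{K^6},$$

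*for all $K\in\mathcal T$ and all $v\in V$, where $v$ is of class $H^2$ in the interior of $K^6$ for the second bound.*

*Proof.* The first bound follows from (2.1). Let $m:=h_K\|\nabla^2v\|_{K^6}$. Two applications of the Poincaré inequality give an affine $\ell$ with $\|\nabla(v-\ell)\|_{K^6}+h_K^{-1}\|v-\ell\|_{K^6}\lesssim m$. This settles the case $K^5\cap\partial D=\emptyset$.

Otherwise, $K^5\cap\partial D$ is covered by boundary faces of cells in $K^6$. The trace inequality shows that $|\ell|\lesssim h_K^{1-d/2}m$ on these faces. If they lie in one hyperplane, with orthogonal projection $\pi$, we replace $\ell$ by $\ell-\ell\circ\pi\in\mathcal L_K$. If not, they lie in at least two of the finitely many hyperplanes bounding $D$. Two such hyperplanes either form an angle $\gtrsim1$ or are parallel at a distance $\gtrsim1$. Hence $|\ell|\lesssim h_K^{1-d/2}m$ on $K^6$, and we replace $\ell$ by zero. In both cases the replacement costs $\lesssim m$. ∎

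## 3. Averaging operator

In this section we construct a substitute in $P$ for the multiplication by a cutoff function.

Let $x_i$ be the mesh vertices and $\lambda_i$ the hat functions. Every $v\in P$ has a unique expansion

$$v=\sum_\mu c_\mu(v)B_\mu,\qquad B_\mu:=\frac{|\mu|!}{\mu!}\prod_i\lambda_i^{\mu_i},$$

where $\mu$ runs over the multi-indices of length $k$ supported in the vertex set of some cell. Given, for each vertex $x_i$, a finite element function $v_i$ on the cells containing $x_i$, we set

$$\mathcal J((v_i)_i):=\sum_\mu\Big(\sum_{i:\,\mu_i>0}\frac{\mu_i}{k}\,c_\mu(v_i)\Big)B_\mu\in P.$$

The weights $\mu_i/k$ sum to one. If $\omega$ is continuous and piecewise affine and $v\in P$, we approximate $\omega v$ near $x_i$ by $\omega(x_i)v$, and we average:

$$\mathcal J_\omega v:=\mathcal J((\omega(x_i)v)_i).$$

By construction, $\mathcal J_\omega v$ vanishes on every cell or face on which $\omega$ or $v$ vanishes identically.

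**Lemma 3.1 (Superapproximation by averaging).** *We have*

$$\|\nabla(\mathcal J_\omega v-\omega v)\|_K\lesssim h_K|\nabla\omega_{|K}|\,\|\nabla v\|_K,\tag{3.1}$$

$$\Big|\int_K\nabla v\cdot\nabla(\mathcal J_\omega v-\omega v)\Big|\lesssim\frac{h_K}{k}|\nabla\omega_{|K}|\,\|\nabla v\|_K^2,\tag{3.2}$$

*for all $k\ge1$, all $v\in P$, and all $K\in\mathcal T$.*

*Proof.* Let $i,j$ run over the vertices of $K$. Since $(x_i-x)\cdot\nabla\lambda_j=\delta_{ij}-\lambda_j$ on $K$, we have

$$\lambda_i(x_i-x)\cdot\nabla B_\mu=(\mu_i-k\lambda_i)B_\mu.$$

This is the simplicial form of a classical identity for Bernstein polynomials [21]. Multiplying by $\omega(x_i)c_\mu(v)/k$ and summing gives

$$\mathcal J_\omega v-\omega v=\frac1kX\cdot\nabla v,\qquad X:=\sum_{i<j}\big(\omega(x_i)-\omega(x_j)\big)\lambda_i\lambda_j(x_i-x_j).$$

The field $X$ is tangent to every face of $K$, and $|\nabla X|\lesssim h_K|\nabla\omega_{|K}|$. For each coordinate derivative $\partial_l$,

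$$\partial_l(X\cdot\nabla v)=\partial_lX\cdot\nabla v+X\cdot\nabla\partial_lv.\tag{3.3}$$

The tangency of $X$ implies that

$$\int_K\partial_lv\,(X\cdot\nabla\partial_lv)=-\frac12\int_K(\operatorname{div}X)(\partial_lv)^2,$$

and (3.2) follows.

To prove (3.1), we use the inequality

$$\int_0^st(s-t)|g'|^2\,dt\le k(k+1)\int_0^s|g|^2\,dt,$$

which follows from the Legendre expansion for any polynomial $g$ of degree at most $k$. We apply it on the segments of $K$ parallel to $x_i-x_j$, with $t=\lambda_i$ and $s=\lambda_i+\lambda_j$. Since $\lambda_i\lambda_j\le1$, we obtain

$$\|\lambda_i\lambda_j(x_i-x_j)\cdot\nabla\partial_lv\|_K\le2k\|\partial_lv\|_K.$$

Inserting this bound in (3.3) proves (3.1). ∎

## 4. Local structure of the Galerkin error

All the constants in this section are independent of $k$. Let $\gamma\in(0,1)$ be the exponent from Lemma 7.2. We measure the local residual of $v\in H^1(D)$ by

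$$\eta_K(v):=\sup\{a(v,\phi)\;:\;\phi\in V(K^1),\ \|\nabla\phi\|\le1\}.$$

This seminorm vanishes on affine functions.

### 4.1. Discrete harmonic functions

**Lemma 4.1 (Small residual).** *Assume that $v\in P$ vanishes on $K^5\cap\partial D$ and that $a(v,\phi_h)=0$ for all $\phi_h\in P_0(K^5)$. Then*

$$\eta_K(v)\lesssim k^{-\gamma/2}\big(\|\nabla v\|_{K^5}+h_K^{-1}\|v\|_{K^5}\big).$$

*Proof.* We normalize the quantity in parentheses to one and set $\varepsilon:=k^{-\gamma}$.

(1) Let $y\in V(K^4)$ satisfy $a(y,\phi)=a(v,\psi_3\phi)$ for all $\phi\in V(K^4)$. Then $\|\nabla y\|\lesssim1$ and

$$a(v-y,\phi)=0\qquad\forall\phi\in V(K^3).\tag{4.1}$$

In particular, $\eta_K(v)\le\|\nabla y\|_{K^1}$.

Let $\xi\in V(K^4)$ satisfy $a(\xi,\phi)=\int_Dy\phi$ for all $\phi\in V(K^4)$. In $D$ we have

$$-\Delta(\psi_3\xi)=\psi_3y-2\nabla\psi_3\cdot\nabla\xi-\xi\Delta\psi_3,$$

so that $\|\Delta(\psi_3\xi)\|\lesssim\|y\|$. Lemma 7.2 provides $\xi_h\in P_0(K^5)$ with $\|\nabla(\psi_3\xi-\xi_h)\|\lesssim\varepsilon h_K\|y\|$. Since $\|y\|^2=a(y,\xi)=a(v,\psi_3\xi-\xi_h)$, we obtain $\|y\|\lesssim\varepsilon h_K$.

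(2) Let $z:=\psi_2(v-y)\in V(K^3)$. By (4.1),

$$\Delta z=2\nabla\psi_2\cdot\nabla(v-y)+(v-y)\Delta\psi_2,$$

whence $h_K\|\Delta z\|\lesssim1$. Lemma 7.2 provides $z_h\in P_0(K^4)$ with $\|\nabla(z-z_h)\|\lesssim\varepsilon$. The function $w:=v-z_h\in P$ coincides with $y+(z-z_h)$ on $K^2$. Therefore,

$$\|\nabla w\|_{K^2}\lesssim1,\qquad\|w\|_{K^2}\lesssim\varepsilon h_K,\qquad|a(w,\phi_h)|\lesssim\varepsilon\|\nabla\phi_h\|\quad\forall\phi_h\in P_0(K^2).$$

The last bound uses $a(y,\phi_h)=a(v,\phi_h)=0$.

(3) Let $\omega:=\omega_1$. Then $\mathcal J_\omega w\in P_0(K^2)$, and $\|\nabla\mathcal J_\omega w\|\lesssim1$ by (3.1). Using (3.2) for the second term below, we find

$$\int_D\omega|\nabla w|^2=a(w,\mathcal J_\omega w)-a(w,\mathcal J_\omega w-\omega w)-\int_Dw\nabla\omega\cdot\nabla w\lesssim\varepsilon+k^{-1}.$$

Since $\omega=1$ on $K^1$, it follows that $\|\nabla y\|_{K^1}\le\|\nabla w\|_{K^1}+\|\nabla(z-z_h)\|\lesssim\varepsilon^{1/2}$. ∎

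### 4.2. Decomposition of the error

We call $z\in V$ a *$K$-atom* if

$$|a(z,\phi)|\le\operatorname{osc}_K(\phi)\qquad\forall\phi\in V.$$

A $K$-atom is harmonic in $D\setminus K^5$ and satisfies $\|\nabla z\|\lesssim1$. The definition does not involve $k$.

**Theorem 4.2 (Decomposition into atoms).** *There is a uniform constant $c_*$ such that, for all $u\in V$ and all $k\ge1$, one can write $u-Ru=\sum_{K\in\mathcal T}t_Kz_K$, where $z_K$ is a $K$-atom and*

$$0\le t_K\le c_*\big(\operatorname{osc}_K(u)+k^{-\gamma/2}\operatorname{osc}_K(u-Ru)\big).\tag{4.2}$$

*Proof.* Set $e:=u-Ru$.

(1) We localize the residual with a partition of unity, as in a posteriori analysis [1]. Let $\theta_K:=\sum_{x_i\in K}\lambda_i/n_i$, where $n_i$ is the number of cells containing $x_i$. Define $e_K\in V$ by

$$a(e_K,\phi)=a\big(e,\theta_K(\phi-\mathcal I\phi)\big)\qquad\forall\phi\in V.$$

Since $\sum_K\theta_K=1$ and $a(e,\mathcal I\phi)=0$, we have $e=\sum_Ke_K$.

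For $\ell\in\mathcal L_K$, we have $\mathcal I\ell=\ell$ on $K^1$. Thus $\phi-\mathcal I\phi=\tilde\phi-\mathcal I\tilde\phi$ on $K^1$, where $\tilde\phi:=\psi_2(\phi-\ell)\in V$. Applying (2.3) to $\tilde\phi$ gives $|a(e_K,\phi)|\lesssim\eta_K(e)\operatorname{osc}_K(\phi)$. Hence $e_K=t_Kz_K$ with a $K$-atom $z_K$ and $0\le t_K\lesssim\eta_K(e)$.

(2) Let $\ell,\ell'\in\mathcal L_K$ realize $\operatorname{osc}_K(u)$ and $\operatorname{osc}_K(Ru)$. Let $u_0\in P_0(K^5)$ satisfy $a(u_0,\phi_h)=a(u-\ell,\phi_h)$ for all $\phi_h\in P_0(K^5)$. Then $\|\nabla u_0\|+h_K^{-1}\|u_0\|\lesssim\operatorname{osc}_K(u)$, and Lemma 4.1 applies to $v:=Ru-\ell'-u_0$. We obtain

$$\eta_K(e)\le\eta_K(u-\ell)+\eta_K(u_0)+\eta_K(v)\lesssim\operatorname{osc}_K(u)+k^{-\gamma/2}\operatorname{osc}_K(Ru).$$

The triangle inequality for $\operatorname{osc}_K$ gives (4.2). ∎

Let $\mathsf N$ be a norm on $\mathbb R^{\mathcal T}$ that is nondecreasing in the absolute value of each entry. We call it *$A$-admissible* if

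$$\mathsf N\Big(\operatorname{osc}\Big(\sum_Kt_Kz_K\Big)\Big)\le A\,\mathsf N(t)$$

for all $t\in\mathbb R^{\mathcal T}$ and all choices of $K$-atoms $z_K$.

**Corollary 4.3 (Transfer of stability).** *If $\mathsf N$ is $A$-admissible and $k^{\gamma/2}\ge2c_*A$, then*

$$\mathsf N(t)\le2c_*\mathsf N(\operatorname{osc}(u)),\qquad\mathsf N(\operatorname{osc}(Ru))\le(1+2c_*A)\,\mathsf N(\operatorname{osc}(u)),$$

*for all $u\in V$, with $t$ from Theorem 4.2.*

*Proof.* By (4.2), $\mathsf N(t)\le c_*\mathsf N(\operatorname{osc}(u))+\frac12\mathsf N(t)$. The second bound follows from $Ru=u-\sum_Kt_Kz_K$. ∎

### 4.3. Decay of the atoms

The exponents $q,\alpha,\beta$ and the distance function $\rho$ are those of §7. Let $U_r(K):=\{x:\operatorname{dist}(x,K^6)<r\}$.

**Lemma 4.4 (Decay).** *Let $h_K\lesssim r\le1$. Let $\nu=d/2-1+\alpha$; if $D$ is convex, $\nu=d/2+\beta$ is also allowed.*

*(i) If $\phi\in V$ is harmonic in $D\cap U_r(K)$, then $\operatorname{osc}_K(\phi)\lesssim(h_K/r)^\nu\|\nabla\phi\|_{U_r(K)}$. If $D$ is convex, then also $\|\nabla\phi\|_K\lesssim(h_K/r)^{d/2}\|\nabla\phi\|_{U_r(K)}$.*

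*(ii) Every $K$-atom $z$ satisfies $\|\nabla z\|_{D\setminus U_r(K)}\lesssim(h_K/r)^\nu$.*

*Proof.* (i) Lemma 2.1 gives the claim if $r\simeq h_K$. We may thus assume that $K^6\subset B(x,r/2)$ for some $x\in K$. The first value of $\nu$ is then given by (7.2) and Lemma 2.1.

In the convex case we use (7.4), which directly gives the bound on $\|\nabla\phi\|_K$. If $\rho\ge h_K$ on $K^6$, we combine (7.4) with the second bound of Lemma 2.1. Otherwise $\rho\lesssim h_K$ on $K^6$, and we combine it with the first.

(ii) Let $S:=D\setminus U_r(K)$, and let $\phi\in V$ satisfy $a(\phi,v)=\int_S\nabla z\cdot\nabla v$ for all $v\in V$. Then $\phi$ is harmonic in $D\cap U_r(K)$ and $\|\nabla\phi\|\le\|\nabla z\|_S$. Since $\|\nabla z\|_S^2=a(z,\phi)\le\operatorname{osc}_K(\phi)$, the claim follows from (i). ∎

## 5. Estimates in the maximum norm

In this section we apply Corollary 4.3 with weighted $\ell^1$-norms. The domain need not be convex.

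### 5.1. Admissible norms

Fix $K\in\mathcal T$ and $r=2^nh_K$ with $n\ge0$. Let $\mathcal T_r(K)$ be the set of the cells $L$ that are far from $K$ and satisfy $r\le r_{KL}<2r$. By (2.2), there is a uniform $\kappa\in(0,1)$ such that $L^6\subset S_r^3$ for all these cells, where

$$S_r^j:=\{x\;:\;j\kappa r\le\operatorname{dist}(x,K^6)\le r/(j\kappa)\},\qquad j\in\{1,2,3\}.$$

**Lemma 5.1 (Sum over a shell).** *If $z\in V$ is harmonic in $D\setminus K^5$, then*

$$\sum_{L\in\mathcal T_r(K)}h_L^{d/2-1}\operatorname{osc}_L(z)\lesssim r^{d/2-1}\|\nabla z\|_{S_r^1}.$$

*Proof.* Let $\mathcal M$ be the Hardy–Littlewood maximal operator and let $f:=(\mathcal M(1_{S_r^2}|\nabla z|^2))^{1/2}$. Since $q>2$, the maximal theorem and (7.1), applied on a covering of $S_r^2$, give

$$\|f\|_{L^q(\mathbb R^d)}\lesssim r^{d/q-d/2}\|\nabla z\|_{S_r^1}.$$

Let $x$ be interior to $L\in\mathcal T_r(K)$, and let $s:=c\min(\rho(x),r)$ with a small uniform $c$. We claim that

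$$\operatorname{osc}_L(z)\lesssim h_L^{d/2+1}f(x)/s.$$

If $L^6\subset B(x,s)$, this follows from (7.3) and the second bound of Lemma 2.1. Otherwise $s\lesssim h_L$, and it follows from $\operatorname{osc}_L(z)\lesssim\|\nabla z\|_{L^6}\lesssim h_L^{d/2}f(x)$.

Averaging over $x\in L$ and summing over $L$ bounds the sum in the statement by a uniform multiple of $\int_{S_r^3}f/\min(\rho,r)$. Now $\rho$ is the distance to a subset of finitely many affine subspaces of codimension two, and the conjugate exponent $q'$ is less than two. Hence $\|1/\min(\rho,r)\|_{L^{q'}(S_r^3)}\lesssim r^{d/q'-1}$, and Hölder's inequality concludes the proof. ∎

**Lemma 5.2 (Weighted $\ell^1$-norms).** *The norm*

$$\mathsf M_s(t):=\sum_{K\in\mathcal T}r_{K_*K}^s\,h_K^{d/2-1}|t_K|$$

*is $A$-admissible with a uniform $A$, for all $K_*\in\mathcal T$ and $s\in\{0,\alpha/2\}$.*

*Proof.* By the triangle inequality, it suffices to consider a single $K$-atom $z$. The cells near $K$ contribute $\lesssim r_{K_*K}^sh_K^{d/2-1}$ to $\mathsf M_s(\operatorname{osc}(z))$. Moreover,

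$$r_{K_*L}\le r_{K_*K}+r_{KL}\le2r_{K_*K}\,r_{KL}/h_K.$$

By Lemmas 5.1 and 4.4(ii), the cells in $\mathcal T_r(K)$ therefore contribute $\lesssim r_{K_*K}^sh_K^{d/2-1}(h_K/r)^{\alpha-s}$. These terms are summable over $r=2^nh_K$. ∎

### 5.2. Best approximation and maximum principle

**Theorem 5.3 (Maximum norm).** *There is a uniform $k_0$ such that (1.1) holds for all $u\in V\cap L^\infty(D)$ and (1.2) holds for all discrete harmonic $v_h\in P$, whenever $k\ge k_0$. The constant $c_k$ depends only on $D$, $\sigma$, and $k$.*

*Proof.* We choose $k_0$ so that Corollary 4.3 applies to the norms of Lemma 5.2. From here on, constants may depend on $k$, which does not affect $k_0$.

Fix $x_*\in K_*\in\mathcal T$, and set $h_*:=h_{K_*}$ and $d_*:=h_*+\operatorname{dist}(x_*,\partial D)$. We use a regularized Green function, as in [23]. Let $\delta$ be supported in $K_*$, with $|\delta|\lesssim_kh_*^{-d}$ and $\int_D\delta v_h=v_h(x_*)$ for all $v_h\in P$. Let $g\in V$ solve $-\Delta g=\delta$.

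(1) We first show that $g=g_1+g_2$ with

$$|\nabla g_1(x)|\lesssim_k(h_*+|x-x_*|)^{1-d},\qquad\|\nabla g_2\|\lesssim_kd_*^{1-d/2}.\tag{5.1}$$

If $d_*\le10h_*$, take $g_1:=0$. Otherwise take $g_1:=\chi\,(\Gamma*\delta)$. Here $\Gamma$ is the fundamental solution of $-\Delta$, shifted by a constant so as to vanish for $|x|=d_*$, and $\chi$ is a standard cutoff equal to one on $B(x_*,d_*/4)$ and supported in $B(x_*,d_*/2)$. In both cases, $\Delta g_2$ is supported in $\overline B(x_*,d_*)$ and $|\Delta g_2|\lesssim_kd_*^{-d}$. Hardy's inequality gives the bound on $g_2$, and the bound on $g_1$ is explicit.

(2) The shells around $K_*$ satisfy

$$\|\nabla g\|_{S_r^1}\lesssim_kr^{1-d/2}\min\big(1,(d_*/r)^\alpha\big).\tag{5.2}$$

For $r\lesssim d_*$, this follows from (5.1). If $r/d_*$ exceeds a large uniform constant, let $\phi\in V$ satisfy $a(\phi,v)=\int_{S_r^1}\nabla g\cdot\nabla v$ for all $v\in V$. This function is harmonic within a distance $\simeq r$ of $x_*$, and it vanishes at a point within a distance $d_*$ of $x_*$. By (7.2),

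$$|\phi|\lesssim(d_*/r)^\alpha r^{1-d/2}\|\nabla g\|_{S_r^1}\quad\text{on }K_*.$$

Since $\|\nabla g\|_{S_r^1}^2=\int_D\delta\phi$, we obtain (5.2).

We now use (5.1) for the cells near $K_*$, and Lemma 5.1 with (5.2) for the others. Summing over the dyadic values of $r$ bounds $\mathsf M_s(\operatorname{osc}(g))$, and Corollary 4.3 transfers these bounds to $Rg$:

$$\mathsf M_0(\operatorname{osc}(Rg))\lesssim_k1+\log(d_*/h_*),\qquad\mathsf M_{\alpha/2}(\operatorname{osc}(Rg))\lesssim_kd_*^{\alpha/2}.\tag{5.3}$$

(3) Let $v\in V\cap L^\infty(D)$, and let $\ell_K$ realize $\operatorname{osc}_K(Rg)$. Then $a(v,Rg)=\sum_Ka(\theta_Kv,Rg-\ell_K)$. Integrating by parts on each cell, as in [19], and using inverse inequalities gives

$$|a(v,Rg)|\lesssim_k\sum_K\|v\|_{L^\infty(K^1)}\,h_K^{d/2-1}\operatorname{osc}_K(Rg).\tag{5.4}$$

For $v_h\in P_0$, we have $(Ru-v_h)(x_*)=a(u-v_h,Rg)$. Thus (5.3) and (5.4) prove (1.1).

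(4) Let $v_h\in P$ be discrete harmonic with $|v_h|\le1$ on $\partial D$. Let $u\in H^1(D)\cap C(\overline D)$ be the harmonic function with the same boundary values, so that $|u|\le1$. Let $u_I\in P$ be its Lagrange interpolant. Then $|u_I|\lesssim_k1$, $v_h-u_I\in P_0$, and

$$(v_h-u_I)(x_*)=a(v_h-u_I,Rg)=a(u-u_I,Rg).$$

If $r_{K_*K}/d_*$ is below a small uniform constant, then $K^1\subset B(x_*,d_*/4)$, and $|\nabla u|\lesssim d_*^{-1}$ in this ball. Hence, for all $K$,

$$\|u-u_I\|_{L^\infty(K^1)}\lesssim_k\min(1,r_{K_*K}/d_*)\le(r_{K_*K}/d_*)^{\alpha/2}.$$

Now (5.4) and the second bound in (5.3) yield $|v_h(x_*)|\lesssim_k1$. ∎

## 6. Estimates in Sobolev norms

In this section we apply Corollary 4.3 with weighted $\ell^p$-norms. For $t\in\mathbb R^{\mathcal T}$, let $\hat t$ be the function equal to $h_K^{-d/2}|t_K|$ on $K$, and set $\mathsf N_p(t):=\|\hat t\|_{L^p(D)}$. For $v\in V$, set $\mathsf g(v):=(\|\nabla v\|_K)_{K\in\mathcal T}$. Lemma 2.1 gives $\mathsf N_p(\operatorname{osc}(v))\lesssim\mathsf N_p(\mathsf g(v))$.

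To prove stability in $W^{1,p}$, it suffices to consider continuous piecewise polynomials of degree $k+d$. Indeed, given $u\in W^{1,1}_0(D)$, add face and cell bubbles to $\mathcal Iu$ to obtain such a function $\tilde u\in V$ with the same moments of order at most $k-1$ as $u$ on all the interfaces and cells. Cellwise integration by parts shows that $R\tilde u=Ru$. Scaling and (2.3) give $\|\nabla\tilde u\|_{L^1(K)}\lesssim_k\|\nabla u\|_{L^1(K^1)}$, and hence $\|\nabla\tilde u\|_{L^p(D)}\lesssim_k\|\nabla u\|_{L^p(D)}$. For piecewise polynomials $v$ of degree $k+d$, we have

$$\mathsf N_p(\mathsf g(v))\simeq_k\|\nabla v\|_{L^p(D)}.\tag{6.1}$$

None of these constants depends on $p\in[1,\infty]$.

### 6.1. Gradient estimates on convex polyhedra

**Theorem 6.1 ($W^{1,p}$-stability).** *Let $D$ be convex. There is a uniform $k_0$ such that (1.3) holds for all $k\ge k_0$, all $p\in[1,\infty]$, and all $u\in W^{1,p}(D)$ with zero trace. The constant $c_k$ depends only on $D$, $\sigma$, and $k$.*

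*Proof.* Every $K$-atom $z$ satisfies, for all $L\in\mathcal T$,

$$\operatorname{osc}_L(z)\lesssim\frac{(h_Kh_L)^{d/2+\beta}}{r_{KL}^{d+2\beta}},\qquad\|\nabla z\|_L\lesssim\frac{h_K^{d/2+\beta}h_L^{d/2}}{r_{KL}^{d+\beta}}.\tag{6.2}$$

If $L$ is near $K$, this follows from $\|\nabla z\|\lesssim1$. Otherwise, apply Lemma 4.4(i) at $L$ and Lemma 4.4(ii) at $K$, both with $r=\frac12\operatorname{dist}(K^6,L^6)$. These are almost diagonal bounds of the kind used in [11].

Let $r(x,y):=h(x)+h(y)+|x-y|$ and $e=\sum_Kt_Kz_K$. By (6.2),

$$\widehat{\operatorname{osc}(e)}(x)\lesssim\int_D\frac{h(x)^\beta h(y)^\beta}{r(x,y)^{d+2\beta}}\,\hat t(y)\,dy,\qquad\widehat{\mathsf g(e)}(x)\lesssim\int_D\frac{h(y)^\beta}{r(x,y)^{d+\beta}}\,\hat t(y)\,dy=:T\hat t(x).$$

The first kernel is symmetric and is at most $h(x)^\beta(h(x)+|x-y|)^{-d-\beta}$, whose integral in $y$ is uniformly bounded. By Schur's test, $\mathsf N_p$ is $A$-admissible with a uniform $A$ independent of $p$. This determines $k_0$.

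The adjoint of $T$ satisfies $|T^*f|\lesssim\mathcal Mf$. Hence $T$ has norm $\lesssim p$ in $L^p(D)$ for $1\le p<\infty$. Moreover,

$$T1(x)\le\int_D(h(x)+|x-y|)^{-d}\,dy\lesssim\Lambda_h.$$

By interpolation between $L^1$ and $L^\infty$, the norm of $T$ is also $\lesssim\Lambda_h$ for all $p$. Corollary 4.3 now gives

$$\mathsf N_p(\mathsf g(u-Ru))\lesssim\min(p,\Lambda_h)\,\mathsf N_p(\mathsf g(u))\qquad\forall u\in V.$$

We conclude by applying this bound to $\tilde u$ and using (6.1). ∎

### 6.2. Estimates based on global regularity

**Lemma 6.2 (Splitting of an atom).** *Every $K$-atom can be written as $z=y+\zeta$, where $y\in V(K^6)$, $\Delta\zeta$ is supported in $K^6$, and*

$$\|\nabla y\|+h_K\|\Delta\zeta\|\lesssim1,\qquad|a(\zeta,\phi)|\lesssim h_K^{-d/2}\|\nabla\phi\|_{L^1(K^7)}\quad\forall\phi\in V.$$

*Proof.* Let $\psi:=\psi_5$, let $\bar z$ be given by (2.1) with $n=6$, and set $y:=\psi(z-\bar z)$. Since $z$ is harmonic outside $K^5$,

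$$\Delta\zeta=-2\nabla\psi\cdot\nabla z-(z-\bar z)\Delta\psi.$$

This gives the first bound and, after integration by parts,

$$a(\zeta,\phi)=-\int_D(z-\bar z)(\phi\Delta\psi+2\nabla\psi\cdot\nabla\phi).$$

By (7.2) and (2.1), $|z-\bar z|\lesssim h_K^{1-d/2}$ on $D\cap\operatorname{supp}\nabla\psi$. If $K^6$ does not meet $\partial D$, then $a(\zeta,\phi)=a(z,\phi)-a(y,\phi)$ vanishes for $\phi$ constant on $K^6$. In all cases we may thus replace $\phi$ by $\phi-\bar\phi$ in the integral, and (2.1) with $p=1$ gives the second bound. ∎

**Theorem 6.3 ($W^{1,p}$-stability without convexity).** *Let $p\in(1,\infty)$ be such that $\Delta:W^{1,p}_0(D)\to W^{-1,p}(D)$ is an isomorphism. There is $k_0=k_0(D,\sigma,p)$ such that*

$$\|\nabla Ru\|_{L^p(D)}\le c(D,\sigma,p,k)\|\nabla u\|_{L^p(D)},$$

*for all $k\ge k_0$ and all $u\in W^{1,p}_0(D)$.*

*Proof.* Constants may depend on $p$ in this proof. Assume first that $p\ge2$. Using Lemma 6.2, write $e=\sum_Kt_Kz_K=Y+Z$ with $Y:=\sum_Kt_Ky_K$ and $Z:=\sum_Kt_K\zeta_K$. The bounded overlap of the patches gives

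$$\mathsf N_p(\mathsf g(Y))\lesssim\mathsf N_p(t),\qquad|a(Z,\phi)|\lesssim\mathsf N_p(t)\|\nabla\phi\|_{L^{p'}(D)}.$$

By Hölder's inequality and the assumption, $\mathsf N_p(\mathsf g(Z))\lesssim\|\nabla Z\|_{L^p(D)}\lesssim\mathsf N_p(t)$. Hence $\mathsf N_p(\mathsf g(e))\lesssim\mathsf N_p(t)$, and $\mathsf N_p$ is admissible with $A=A(D,\sigma,p)$. Corollary 4.3 and (6.1) give the claim.

If $p<2$, the assumption also holds for $p'$ by duality. We then use the identity $a(Ru,\phi)=a(u,R\phi)$ for $\phi\in W^{1,p'}_0(D)$, the result for $p'$, and the assumption for $p$. ∎

**Theorem 6.4 ($L^2$-estimate).** *Let $D$ be convex. There are uniform constants $k_0$ and $c$ such that (1.4) holds for all $k\ge k_0$ and all $u\in V$.*

*Proof.* Let $\mathsf N(t):=(\sum_Kh_K^{-2}t_K^2)^{1/2}$, and let $Y,Z$ be as above. Then $\mathsf N(\operatorname{osc}(Y))\lesssim\mathsf N(t)$. Lemma 2.1 and $H^2$-regularity in convex domains [15, Ch. 3] give

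$$\mathsf N(\operatorname{osc}(Z))\lesssim\|\nabla^2Z\|\lesssim\|\Delta Z\|\lesssim\mathsf N(t).$$

Thus $\mathsf N$ is admissible with a uniform constant.

Let $\xi\in V$ solve $-\Delta\xi=u-Ru$. By Corollary 4.3, $\xi-R\xi=\sum_Kt_Kz_K$ with $\mathsf N(t)\lesssim\|\nabla^2\xi\|\lesssim\|u-Ru\|$. For all $v_h\in P_0$,

$$\|u-Ru\|^2=a(u-v_h,\xi-R\xi)\le\sum_Kt_K\operatorname{osc}_K(u-v_h)\lesssim\mathsf N(t)\,\|h\nabla(u-v_h)\|.\qquad∎$$

### 6.3. Necessity of the logarithms

Let $Q\subset D$ be a closed convex polytope containing the origin in its interior. Let $G_n$ be the closure of $2^{-n}Q\setminus2^{-n-1}Q$. Let $\mathcal T_\infty$ be a locally finite matching triangulation of $\mathbb R^d\setminus\{0\}$ that resolves $\partial Q$ and is invariant under $x\mapsto2x$. Consider meshes $\mathcal T_J$ of $D$ that agree with $\mathcal T_\infty$ on $G_0\cup\dots\cup G_J$. If the mesh is fixed outside $Q$ and the innermost faces are joined to the origin, these meshes are uniformly shape-regular and $\Lambda_h$ grows linearly in $J$.

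**Proposition 6.5 (Lower bound).** *For all $k\ge1$ and $s\in\{0,1\}$, there are $u_J\in C_c^\infty(D)$ and $C$, independent of $J$, such that*

$$|u_J|_{W^{s,\infty}(D)}\le C,\qquad|Ru_J|_{W^{s,\infty}(D)}\ge J/C-C.$$

*Proof.* (1) Let $X_t$ be the space of the finite element functions on $\mathcal T_\infty$ with $v(2x)=2^tv(x)$. Its dimension is finite and independent of $t$. Its members are the sums $\sum_{n\in\mathbb Z}2^{-nt}\phi_h(2^n\cdot)$, with $\phi_h$ a compactly supported finite element function.

Take $t:=2-d-s$ and $b(v,w):=\int_{G_0}\nabla v\cdot\nabla w$ on $X_s\times X_t$. By scaling, pairing $v\in X_s$ with the above sum gives $\int_{\mathbb R^d}\nabla v\cdot\nabla\phi_h$, and the same holds with $s$ and $t$ exchanged. The two kernels of $b$ therefore consist of the discrete harmonic functions in $X_s$ and $X_t$. The first contains a nonzero homogeneous polynomial of degree $s$, so the second contains some $w\ne0$.

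If $t=0$, that is, if $d=2$ and $s=0$, we instead let $w$ minimize $\|\nabla w\|_{G_0}$ among the finite element functions with $w(x/2)=w(x)+1$. This function is also discrete harmonic.

In all cases $w$ is unbounded near the origin. It is not harmonic in $\mathbb R^d\setminus\{0\}$, since analyticity would make it a single polynomial. Hence there is $\phi\in C_c^\infty(\mathbb R^d\setminus\{0\})$ with $\int\nabla\phi\cdot\nabla w=1$.

(2) Let $G:=G_1\cup\dots\cup G_{J-1}$, and let $u_J$ be the sum of those functions $2^{-ns}\phi(2^n\cdot)$ that are supported in $G$. Then $|u_J|_{W^{s,\infty}(D)}\le C$. Let $w_J\in P_0$ agree with $w$ at the Lagrange nodes in $G$ and vanish at the other nodes. If $t=0$, we use the value $J$ instead of zero at the remaining nodes in $2^{-J}Q$. By scaling,

$$a(Ru_J,w_J)=a(u_J,w_J)\ge J-C.$$

A nodal basis function $\varphi$ of $P$ satisfies $a(\varphi,w_J)=0$ unless its node lies in $G_n$ with $n\in\{0,J\}$. In that case $|a(\varphi,w_J)|\le C2^{ns}$. At these boundedly many nodes, the function $Ru_J-s\,Ru_J(0)$ is bounded by $C2^{-ns}|Ru_J|_{W^{s,\infty}(D)}$. Expanding it in the nodal basis gives $a(Ru_J,w_J)\le C|Ru_J|_{W^{s,\infty}(D)}$. ∎

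## 7. Technical results for the Laplace operator

We gather here the regularity estimates and the approximation result used above.

Fix a decomposition of $\partial D$ into finitely many convex $(d-1)$-polytopes meeting face to face, using the facets if $D$ is convex. Let $\Sigma$ be the union of their relative boundaries, and let $\rho:=\operatorname{dist}(\cdot,\Sigma)$. There is $c_D>0$ such that $B(x,2c_D\rho(x))$ meets at most one of these polytopes.

**Lemma 7.1 (Harmonic functions).** *There are $q>2$ and $\alpha,\beta\in(0,1)$, depending only on $D$, with the following property. Let $x\in\overline D$, let $0<r\le1$, let $z\in V$ be harmonic in $D\cap B(x,2r)$, and set $E:=r^{-d/2}\|\nabla z\|_{B(x,2r)}$. Then*

$$\|\nabla z\|_{L^q(B(x,r))}\lesssim r^{d/q}E,\tag{7.1}$$

$$\sup_{y,y'\in B(x,s)}|z(y)-z(y')|+s^{1-d/2}\|\nabla z\|_{B(x,s)}\lesssim(s/r)^\alpha rE,\qquad0<s\le r.\tag{7.2}$$

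*If $r\le c_D\rho(x)$, then*

$$|\nabla z|+r|\nabla^2z|\lesssim E\quad\text{in }D\cap B(x,r).\tag{7.3}$$

*If $D$ is convex, then, with $\rho_r:=\min(\rho,r)$,*

$$|\nabla z|+\rho_r|\nabla^2z|\lesssim(\rho_r/r)^\beta E\quad\text{in }D\cap B(x,r).\tag{7.4}$$

*Proof.* The bound (7.1) is the Gehring–Meyers estimate, and (7.2) is the De Giorgi estimate combined with Caccioppoli's inequality. Both hold up to a Lipschitz boundary; see [14, Chs. 6–7]. The bound (7.3) follows from odd reflection and interior estimates.

At points $y$ with $\rho(y)\ge r/10$, (7.4) follows from (7.3). Otherwise, let $y_0\in\Sigma$ be closest to $y$. By (7.2), $|z|\lesssim rE$ in $B(y_0,r/4)$. Let $\vartheta<\pi$ be the largest dihedral angle of $D$, and choose $\beta$ with $(1+\beta)\vartheta<\pi$. Rescale $B(y_0,r/4)$ to the unit ball. In suitable cylindrical coordinates $(\varrho,\varphi,x'')$, the domain lies in the wedge $|\varphi|<\vartheta/2$. The function

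$$C\varrho^{1+\beta}\cos((1+\beta)\varphi)+|x''|^2-\tfrac{d-2}{2}\varrho^2$$

is harmonic in this wedge. For $C$ large, it dominates $\varrho^2+|x''|^2$ in the part of the wedge inside the unit ball. The maximum principle then gives $|z|\lesssim rE(\rho(y)/r)^{1+\beta}$ in $B(y,\rho(y))$. Caccioppoli's inequality and (7.3), on a ball of radius $\simeq\rho(y)$, yield (7.4). ∎

We decrease $q>2$, if necessary, so that $1/q\ge1/2-1/d$ and $\Delta:W^{1,q}_0(D)\to W^{-1,q}(D)$ is an isomorphism. The latter property holds for $q$ near $2$ by [17].

**Lemma 7.2 (Approximation at high degree).** *There is $\gamma\in(0,1)$, depending only on $D$, such that*

$$\min_{z_h\in P_0(K^{n+1})}\|\nabla(z-z_h)\|\lesssim k^{-\gamma}h_K\|\Delta z\|,$$

*for all $k\ge1$, all $K\in\mathcal T$, all $n\le4$, and all $z\in V(K^n)$ with $\Delta z\in L^2(D)$.*

*Proof.* Normalize so that $h_K\|\Delta z\|=1$. Then $\|\nabla z\|+h_K^{-1}\|z\|\lesssim1$.

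(1) The function $\Delta z$ is supported in $K^n$, and it has zero mean if $K^n$ does not meet $\partial D$. If $K^n$ meets $\partial D$, the zero extension of any test function vanishes on a fixed fraction of a ball of radius $\simeq h_K$ containing $K^n$. In both cases, the Sobolev–Poincaré inequality gives $\|\Delta z\|_{W^{-1,q}(D)}\lesssim h_K^{d/q-d/2}$. The same bound then holds for $\|\nabla z\|_{L^q(D)}$.

(2) Let $\tau>0$ be below a small uniform constant. Let $\chi$ be a smooth cutoff that vanishes within a distance $2\tau h_K$ of $\mathbb R^d\setminus D$, equals one beyond the distance $4\tau h_K$, and satisfies $|\nabla^j\chi|\lesssim(\tau h_K)^{-j}$ for $j\le2$. The set $K^n\cap\{\chi\ne1\}$ has measure $\lesssim\tau h_K^d$. Hardy's inequality in $L^q$ and Hölder's inequality give

$$\|\nabla(z-\chi z)\|\lesssim\tau^{1/2-1/q}.$$

Since $\chi z$ has compact support in $D$, we also have $\|\nabla^2(\chi z)\|=\|\Delta(\chi z)\|\lesssim\tau^{-2}h_K^{-1}$. Let $\tilde z$ be the mollification of $\chi z$ at radius $\tau^3h_K$. It vanishes on $\partial D$ and outside $K^{n+1}$, and

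$$\|\nabla(\chi z-\tilde z)\|\lesssim\tau,\qquad\|\nabla^2\tilde z\|_{L^\infty(D)}\lesssim\tau^{-2-3d/2}h_K^{-1-d/2}.$$

(3) Let $z_h:=\sum_\mu\tilde z(x_\mu)B_\mu\in P_0(K^{n+1})$ be the Bernstein approximation, where $x_\mu:=\sum_i\mu_ix_i/k$. On a cell of $K^{n+1}$ having $x_i$ and $x_j$ as vertices,

$$(x_i-x_j)\cdot\nabla z_h=\sum_{|\nu|=k-1}k\big(\tilde z(x_{\nu+e_i})-\tilde z(x_{\nu+e_j})\big)B_\nu.$$

The functions $B_\nu$ are nonnegative, sum to one, and satisfy $\sum_\nu|x_{\nu+e_i}-x|^2B_\nu(x)\lesssim h_K^2/k$. Taylor's formula therefore gives

$$|\nabla(\tilde z-z_h)|\lesssim k^{-1/2}h_K\|\nabla^2\tilde z\|_{L^\infty(D)}.$$

Altogether,

$$\|\nabla(z-z_h)\|\lesssim\tau^{1/2-1/q}+\tau+k^{-1/2}\tau^{-2-3d/2}.$$

Taking $\tau\simeq k^{-1/(6+3d)}$ proves the claim with $\gamma=(1/2-1/q)/(6+3d)$. ∎

## References

1. I. Babuška and W. C. Rheinboldt. Error estimates for adaptive finite element computations. *SIAM J. Numer. Anal.*, 15, 1978.
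2. R. E. Bank and H. Yserentant. On the $H^1$-stability of the $L_2$-projection onto finite element spaces. *Numer. Math.*, 126, 2014.
3. A. Demlow, J. Guzmán, and A. H. Schatz. Local energy estimates for the finite element method on sharply varying grids. *Math. Comp.*, 80, 2011.
4. A. Demlow, D. Leykekhman, A. H. Schatz, and L. B. Wahlbin. Best approximation property in the $W^1_\infty$ norm for finite element methods on graded meshes. *Math. Comp.*, 81, 2012.
5. A. Demlow and R. Stevenson. Convergence and quasi-optimality of an adaptive finite element method for controlling $L_2$ errors. *Numer. Math.*, 117, 2011.
6. L. Diening, J. Rolfes, and A. J. Salgado. Pointwise gradient estimate of the Ritz projection. *SIAM J. Numer. Anal.*, 62, 2024.
7. L. Diening and J. Storn. Optimal AFEM convergence for any bulk parameter smaller than one. arXiv:2610.39719, 2026.
8. L. Diening, J. Storn, and T. Tscherpel. On the Sobolev and $L^p$-stability of the $L^2$-projection. *SIAM J. Numer. Anal.*, 59, 2021.
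9. K. Eriksson. An adaptive finite element method with efficient maximum norm error control for elliptic problems. *Math. Models Methods Appl. Sci.*, 4, 1994.
10. A. Ern and J.-L. Guermond. Finite element quasi-interpolation and best approximation. *ESAIM Math. Model. Numer. Anal.*, 51, 2017.
11. M. Frazier and B. Jawerth. A discrete transform and decompositions of distribution spaces. *J. Funct. Anal.*, 93, 1990.
12. T. Gantumur. Optimal adaptive finite element methods in $W^{1,p}$. arXiv:2611.11668, 2026.
13. H. Gao and W. Qiu. The pointwise stabilities of piecewise linear finite element method on non-obtuse tetrahedral meshes of nonconvex polyhedra. arXiv:2103.05223, 2021.
14. E. Giusti. *Direct Methods in the Calculus of Variations*. World Scientific, 2003.
15. P. Grisvard. *Elliptic Problems in Nonsmooth Domains*. Pitman, 1985.
16. J. Guzmán, D. Leykekhman, J. Rossmann, and A. H. Schatz. Hölder estimates for Green's functions on convex polyhedral domains and their applications to finite element methods. *Numer. Math.*, 112, 2009.
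17. D. Jerison and C. E. Kenig. The inhomogeneous Dirichlet problem in Lipschitz domains. *J. Funct. Anal.*, 130, 1995.
18. D. Leykekhman and B. Li. Weak discrete maximum principle of finite element methods in convex polyhedra. *Math. Comp.*, 90, 2021.
19. D. Leykekhman and B. Vexler. Finite element pointwise results on convex polyhedral domains. *SIAM J. Numer. Anal.*, 54, 2016.
20. B. Li. Maximum-norm stability of the finite element method for the Neumann problem in nonconvex polygons with locally refined mesh. *Math. Comp.*, 91, 2022.
21. G. G. Lorentz. *Bernstein Polynomials*. University of Toronto Press, 1953.
22. J. A. Nitsche and A. H. Schatz. Interior estimates for Ritz–Galerkin methods. *Math. Comp.*, 28, 1974.
23. R. Rannacher and R. Scott. Some optimal error estimates for piecewise linear finite element approximations. *Math. Comp.*, 38, 1982.
24. A. H. Schatz. A weak discrete maximum principle and stability of the finite element method in $L_\infty$ on plane polygonal domains. I. *Math. Comp.*, 34, 1980.
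25. A. H. Schatz and L. B. Wahlbin. On the quasi-optimality in $L_\infty$ of the $\mathring H^1$-projection into finite element spaces. *Math. Comp.*, 38, 1982.
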